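\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=2.54cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Concave curvature functionals and homogeneous Einstein metrics on $S^3\times S^3$ and related spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

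\maketitle

\begin{abstract}
Let $G/H$ be a compact homogeneous space such that $N_G(H)/H$ is locally isomorphic to $SU(2)\times SU(2)$ and the non-trivial isotropy summands are pairwise inequivalent. By maximising a curvature functional under trace constraints, we show that every $G$-invariant Einstein metric on $G/H$ is preserved by an additional diagonal $SU(2)$. It follows, with no computer calculations, that a left-invariant Einstein metric on $S^3\times S^3$ is homothetic to the product metric or to the nearly K\"ahler one. We also find all the $Sp(p+1)\times Sp(q+1)$-invariant Einstein metrics on $S^{4p+3}\times S^{4q+3}$.
\end{abstract}

\section{Introduction}\label{sec_intro}

The classification of compact homogeneous Einstein manifolds is a long-standing problem in Riemannian geometry. In the simply connected case, it was solved in dimensions~4, 5 and~7 in~\cite{J69}, \cite{ADF96} and~\cite{N04}. In dimension~6, Nikonorov and Rodionov~\cite{NR03} reduced it to finding the left-invariant Einstein metrics on $SU(2)\times SU(2)=S^3\times S^3$. Up to homothety, two such metrics are classical: the product of two round metrics and Jensen's nearly K\"ahler metric. The question is whether there are others.

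According to~\cite{NR03}, there are no others among the metrics preserved by a circle of inner automorphisms. With the aid of computer algebra, Belgun, Cort\'es, Haupt and Lindemann~\cite{BCHL18} replaced the circle by any non-trivial finite group other than~$\mathbb Z_2$. Their work left open the case of $\mathbb Z_2$ and the generic case, in which the metric has no extra symmetry.

This paper treats the question within a larger class of spaces. Let $G$ be a compact connected Lie group and $H$ a closed connected subgroup such that $N_G(H)/H$ has Lie algebra $\mathfrak{su}(2)\oplus\mathfrak{su}(2)$. Write $\mathcal M$ for the set of $G$-invariant metrics on $M=G/H$. The solutions of
\begin{align}\label{eq_E}
\Ric g=\lambda g,\qquad g\in\mathcal M,
\end{align}
are the critical points of the scalar curvature $S$ among metrics of fixed volume; see~\cite{WZ86}. Under this constraint, $S$ is unbounded above, and its critical points are hard to locate.

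Our formulation in terms of constrained maxima follows Pulemotov's work~\cite{P20} on the prescribed Ricci curvature problem. There, the constraint is a trace, the solutions are global maxima, and the decisive estimates come from the curvature attached to intermediate subalgebras. As~\cite{P20} points out, its existence theorems have no counterparts for~\eqref{eq_E}. We use a similar formulation to prove uniqueness instead. Given an Einstein metric, we freeze the angles between the two copies of $\mathfrak{su}(2)$ and impose two trace constraints. The curvature of two three-dimensional quotients confines the metric to a convex set on which a suitable modification of $S$ is strictly concave. The metric is therefore the only global maximum, and it inherits the symmetries of the functional.

Section~\ref{sec_gen} carries this out and proves our main result, Theorem~\ref{thm_sym}. It says that, if the non-trivial isotropy summands of $M$ are pairwise inequivalent, then every solution of~\eqref{eq_E} is invariant under a diagonal three-dimensional subgroup of $N_G(H)/H$. The 21 unknowns that describe the metric on $\mathfrak{su}(2)\oplus\mathfrak{su}(2)$ are thus reduced to three.

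Section~\ref{sec_S3} deduces the classification on $S^3\times S^3$, and hence in dimension~6. The argument for $S^3\times S^3$ does not depend on~\cite{NR03} or~\cite{BCHL18}.\footnote{I have an unconfirmed recollection that the case of $S^3\times S^3$ was announced in 2026 by S.~Liu and L.~Schwachh\"ofer, through a reduction to~\cite{BCHL18}. I can give no reference and use nothing from it. If the recollection is accurate, priority for that case is theirs, and the contribution of this paper consists of the general Theorem~\ref{thm_sym}, its computer-free proof, and Theorem~\ref{thm_spheres}.}

Section~\ref{sec_spheres} deals with $S^{4p+3}\times S^{4q+3}$ for $p,q\ge1$. Ziller~\cite{Z82} proved that $S^{4p+3}$ carries exactly two $Sp(p+1)$-invariant Einstein metrics up to scaling: the round one and the one found in~\cite{J73}. Einstein metrics on bundles over products of quaternionic K\"ahler manifolds were constructed in~\cite{W92}. We prove that $S^{4p+3}\times S^{4q+3}$ has exactly eight $Sp(p+1)\times Sp(q+1)$-invariant Einstein metrics up to scaling and the action of the normaliser.

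\section{Preliminaries}\label{sec_prelim}

Let $\mathfrak g$ and $\mathfrak h$ be the Lie algebras of $G$ and $H$. Fix an $\Ad(G)$-invariant scalar product $Q$ on $\mathfrak g$ and the $Q$-orthogonal decomposition
\begin{align*}
\mathfrak g=\mathfrak h\oplus\mathfrak m,\qquad \mathfrak m=\mathfrak n\oplus\mathfrak l,
\end{align*}
where $\mathfrak n$ consists of the vectors in $\mathfrak m$ fixed by $\Ad(H)$. Then $\mathfrak n$ is a subalgebra isomorphic to the Lie algebra of $N_G(H)/H$. By assumption, it is the sum of two ideals $\mathfrak u$ and $\mathfrak v$ isomorphic to~$\mathfrak{su}(2)$. We regard the elements of $\mathcal M$ as $\Ad(H)$-invariant scalar products on~$\mathfrak m$. When the letters $i,j,k$ appear together, they form a permutation of $1,2,3$. This permutation is cyclic in formulas with Lie brackets or wedge products.

\subsection{The structure matrices}

The \emph{structure matrix} $A$ of a basis $b_1,b_2,b_3$ of $\mathfrak{su}(2)$ is defined by $[b_j,b_k]=\sum_lA_{li}b_l$. It is symmetric and definite, and the Killing form has matrix $-2\adj A$ in this basis; see~\cite[\S4]{M76}. Here, $\adj A=(\det A)A^{-1}$. A basis is \emph{standard} if its structure matrix is the identity. Any two standard bases differ by an inner automorphism. The bases with a given structure matrix $A>0$ are precisely those of the form
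\begin{align}\label{eq_basis}
b_i=\sqrt{\det A}\,\sum_l(A^{-1/2})_{li}\,e_l
\end{align}
with $(e_l)$ standard.

Consider a scalar product $g_0$ on $\mathfrak n$. The singular value decomposition yields $g_0$-orthonormal bases $(u_i)$ of $\mathfrak u$ and $(v_i)$ of $\mathfrak v$ such that
\begin{align*}
g_0(u_i,v_l)=-c_i\delta_{il},\qquad c_i\in(-1,1).
\end{align*}
Negating a basis if necessary, we may assume that their structure matrices $A$ and $A'$ are positive-definite. Let $(e_i)$ and $(f_i)$ be the standard bases associated with $(u_i)$ and $(v_i)$ by~\eqref{eq_basis}. Put
\begin{align*}
\eta_i=\frac1{1-c_i^2},\qquad \hat c_i=c_jc_k,\qquad
X_{li}=\sqrt{\frac{\eta_1\eta_2\eta_3}{\eta_l\eta_i}}\,A_{li},\qquad
Y_{li}=\sqrt{\frac{\eta_1\eta_2\eta_3}{\eta_l\eta_i}}\,A'_{li}.
\end{align*}
The vectors $\sqrt{\eta_i}\,u_i$ project to an orthonormal basis of the quotient $\mathfrak n/\mathfrak v$, and $X$ is the structure matrix of this basis. The matrix $Y$ plays the same role for $\mathfrak n/\mathfrak u$.

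We call $(\mathbf c,X,Y)$, where $\mathbf c=(c_1,c_2,c_3)$, the \emph{data} of~$g_0$. With $(e_i)$ and $(f_i)$ fixed, the construction can be reversed. Every $\mathbf c\in(-1,1)^3$ and every pair of positive-definite matrices $X,Y$ then define a scalar product on $\mathfrak n$, which depends smoothly on them.

\subsection{The scalar curvature functional and its reduction}

Denote by $S_0(g_0)$ and $\Ric_0$ the scalar and Ricci curvatures of the left-invariant metric defined by $g_0$ on $SU(2)\times SU(2)$. Let $\det g_0$ be the Gram determinant of $e_1,e_2,e_3,f_1,f_2,f_3$. Write
\begin{align*}
\tau_1=\sum_ig_0(e_i,e_i),\qquad\tau_2=\sum_ig_0(f_i,f_i),\qquad \sigma_2(X)=\tfrac12\big((\tr X)^2-\tr X^2\big).
\end{align*}

\begin{lemma}\label{lem_formulas}
If $g_0$ has data $(\mathbf c,X,Y)$, then
\begin{gather}
S_0(g_0)=\sigma_2(X)+\sigma_2(Y)-\frac12\sum_{i,l}\eta_l\big(X_{li}^2+Y_{li}^2-2c_l\hat c_iX_{li}Y_{li}\big),\label{eq_S0}\\
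\tau_1=\frac{\sum_i\eta_iX_{ii}}{\det X},\qquad \tau_2=\frac{\sum_i\eta_iY_{ii}}{\det Y},\qquad
\det g_0=\frac{\eta_1\eta_2\eta_3}{(\det X\det Y)^2}.\label{eq_tau}
\end{gather}
\end{lemma}

\begin{proof}
The scalar curvature of a compact homogeneous space is
\begin{align}\label{eq_scal}
-\frac12\sum_aB(E_a,E_a)-\frac14\sum_{a,b}|[E_a,E_b]_{\mathfrak m}|^2,
\end{align}
where $B$ is the Killing form and $(E_a)$ is an orthonormal basis of $\mathfrak m$; see~\cite[Chapter~7]{B87}. We apply this to $SU(2)\times SU(2)$. In the basis $(u^i,v^i)$ dual to $(u_i,v_i)$, the only non-zero scalar products are $|u^i|^2=|v^i|^2=\eta_i$ and $\langle u^i,v^i\rangle=c_i\eta_i$. The first term of~\eqref{eq_scal} is therefore
\begin{align*}
\sum_i\eta_i(\adj A+\adj A')_{ii}=\tr\adj X+\tr\adj Y=\sigma_2(X)+\sigma_2(Y).
\end{align*}
The Lie bracket is the tensor $\sum_{i,l}(A_{li}\,u^j\wedge u^k\otimes u_l+A'_{li}\,v^j\wedge v^k\otimes v_l)$, in which the summands for distinct pairs $(i,l)$ are orthogonal. Hence the second term is
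\begin{align*}
-\frac12\sum_{i,l}\eta_j\eta_k\big(A_{li}^2+(A'_{li})^2-2c_l\hat c_iA_{li}A'_{li}\big).
\end{align*}
Since $\sqrt{\eta_j\eta_k}\,A_{li}=\sqrt{\eta_l}\,X_{li}$, and likewise for $A'$ and $Y$, we obtain~\eqref{eq_S0}.

By~\eqref{eq_basis}, we have $\tau_1=\tr A/\det A$, $\tau_2=\tr A'/\det A'$ and $\det g_0=(\eta_1\eta_2\eta_3)^{-1}(\det A\det A')^{-2}$. Formulas~\eqref{eq_tau} follow because $\det X=\sqrt{\eta_1\eta_2\eta_3}\det A$ and $\det Y=\sqrt{\eta_1\eta_2\eta_3}\det A'$.
\end{proof}

We say $g\in\mathcal M$ is \emph{adapted} if it is the orthogonal sum of a scalar product $g_0$ on $\mathfrak n$ and an $\ad(\mathfrak n)$-invariant scalar product $g_{\mathfrak l}$ on~$\mathfrak l$. The next lemma is the standard expansion of $S$ along the subalgebra $\mathfrak h\oplus\mathfrak n$; cf.~\cite[Chapter~9]{B87} and~\cite[Section~3]{P20}.

\begin{lemma}\label{lem_split}
If $g$ is adapted, then
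\begin{align*}
S(g)=S_0(g_0)-\kappa_1\tau_1-\kappa_2\tau_2+\kappa_0,
\end{align*}
where $\kappa_0\in\mathbb R$ and $\kappa_1,\kappa_2\ge0$ depend only on $g_{\mathfrak l}$.
\end{lemma}

\begin{proof}
Use~\eqref{eq_scal} with a basis compatible with $\mathfrak n\oplus\mathfrak l$. For $Z\in\mathfrak n$, the operator $\ad Z$ vanishes on $\mathfrak h$ and is skew-symmetric on~$\mathfrak l$. Thus, $B(Z,Z)=B_{\mathfrak n}(Z,Z)-|\ad Z|_{\mathfrak l}|^2$, where $B_{\mathfrak n}$ is the Killing form of $\mathfrak n$. The contribution of $|\ad Z|_{\mathfrak l}|^2$ cancels that of the brackets $[\mathfrak n,\mathfrak l]$. Apart from $S_0(g_0)$, the only remaining term that involves $g_0$ is minus the pairing of $g_0$ with
\begin{align*}
\frac14\sum_{E_a,E_b\in\mathfrak l}[E_a,E_b]_{\mathfrak n}\otimes[E_a,E_b]_{\mathfrak n}.
\end{align*}
This tensor is positive-semidefinite and $\ad(\mathfrak n)$-invariant. It therefore equals $\sum_i(\kappa_1e_i\otimes e_i+\kappa_2f_i\otimes f_i)$ for some $\kappa_1,\kappa_2\ge0$.
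\end{proof}

\subsection{Restrictions to slices}\label{subsec_slice}

The constant $\lambda$ in~\eqref{eq_E} is positive. Otherwise, by Bochner's theorem~\cite[Theorem~1.84]{B87}, all Killing fields on $M$ would be parallel and would commute, which contradicts $[\mathfrak n,\mathfrak n]=\mathfrak n$. From now on, we scale Einstein metrics so that $\lambda=\frac12$.

Given an adapted metric $g$ such that $g_0$ has data $(\mathbf c,X,Y)$, introduce the numbers
\begin{align*}
\omega_1=\frac{\kappa_1}{\det X},\qquad \omega_2=\frac{\kappa_2}{\det Y},\qquad
L_1=1-\omega_1\sum_i\eta_iX_{ii},\qquad L_2=1-\omega_2\sum_i\eta_iY_{ii}.
\end{align*}
Treating these four numbers as \emph{constants}, define a functional on the set of all data by
\begin{align}\label{eq_Psi}
\Psi=S_0-\sum_i\eta_i(\omega_1X_{ii}+\omega_2Y_{ii})+\frac12\log(\eta_1\eta_2\eta_3)-L_1\log\det X-L_2\log\det Y.
\end{align}

\begin{proposition}\label{prop_var}
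If $g$ is an adapted Einstein metric, then its data form a critical point of $\Psi$.
\end{proposition}

\begin{proof}
Vary $g_0$ while keeping $g_{\mathfrak l}$ fixed. By~\eqref{eq_tau} and Lemma~\ref{lem_split}, the functionals $\Psi$ and $S+\frac12\log\det g_0$ have the same differential at the data of~$g$. The derivative of the latter in a direction $\delta$ is $\langle\frac12g-\Ric g,\delta\rangle=0$.
\end{proof}

The following Bochner-type estimate comes from the quotients $\mathfrak n/\mathfrak v$ and $\mathfrak n/\mathfrak u$.

\begin{proposition}\label{prop_bound}
Let $g$ be an adapted Einstein metric. The least eigenvalues $\alpha_0$ and $\beta_0$ of $X$ and $Y$ satisfy
\begin{align}\label{eq_bound}
\alpha_0^2+2\omega_1\alpha_0\ge1,\qquad \beta_0^2+2\omega_2\beta_0\ge1.
\end{align}
In particular, $L_1\le\alpha_0^2$ and $L_2\le\beta_0^2$.
\end{proposition}

\begin{proof}
Choose a unit vector $Z\in\mathfrak n$ that is $g_0$-orthogonal to $\mathfrak v$ and projects to an $\alpha_0$-eigenvector of $X$ in $\mathfrak n/\mathfrak v$. Put $\zeta=g_0(Z,\cdot)$. Differentiating the formula of Lemma~\ref{lem_split} in the direction $\zeta\otimes\zeta$, we find
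\begin{align*}
\frac12=\Ric_0(Z,Z)+\kappa_1\sum_i\zeta(e_i)^2.
\end{align*}
For an orthonormal basis $(E_a)$ of $\mathfrak n$, the Ricci formula for unimodular groups~\cite[Chapter~7]{B87} reads
\begin{align*}
\Ric_0(Z,Z)=\frac14\sum_{a,b}\zeta([E_a,E_b])^2-\frac14\big|\ad Z|_{\mathfrak n}+(\ad Z|_{\mathfrak n})^*\big|^2.
\end{align*}
The form $\zeta$ vanishes on the ideal $\mathfrak v$. We may therefore compute the last sum in $\mathfrak n/\mathfrak v$, where it equals $2\alpha_0^2$. By~\eqref{eq_basis} applied to $\mathfrak n/\mathfrak v$, we also have $\sum_i\zeta(e_i)^2=\alpha_0/\det X$. Thus, $\frac12\le\frac12\alpha_0^2+\omega_1\alpha_0$. Since $\eta_i\ge1$ and $X_{ii}\ge\alpha_0$, it follows that $L_1\le1-3\omega_1\alpha_0\le\alpha_0^2$. The argument for $Y$ is the same.
\end{proof}

\begin{definition}
The \emph{slice} of an adapted Einstein metric $g$ with data $(\mathbf c,X,Y)$ is the convex set $\mathcal C(g)$ of pairs of symmetric matrices $(X',Y')$ such that
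\begin{align*}
\tr X'=\tr X,\qquad\tr Y'=\tr Y,\qquad X'\ge\alpha_0I,\qquad Y'\ge\beta_0I.
\end{align*}
\end{definition}

\section{The general results}\label{sec_gen}

We now show that invariant Einstein metrics on $M$ have additional symmetries.

\subsection{Einstein metrics and diagonal subalgebras}

Our theorems require one assumption on the isotropy representation.

\begin{hypothesis}\label{hyp}
The representation $\Ad(H)|_{\mathfrak l}$ is a sum, possibly empty, of pairwise inequivalent irreducible representations.
\end{hypothesis}

\begin{remark}\label{rem_adapted}
Under Hypothesis~\ref{hyp}, every $g\in\mathcal M$ is adapted. Indeed, by Schur's lemma, $\mathfrak n$ and the irreducible summands of $\mathfrak l$ are mutually $g$-orthogonal, and $g$ is a multiple of $Q$ on each of these summands. They are preserved by $\ad(\mathfrak n)$, which commutes with $\Ad(H)$. We use the hypothesis in no other way. Without it, the two theorems below still hold for adapted metrics.
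\end{remark}

\begin{theorem}\label{thm_max}
Let Hypothesis~\ref{hyp} hold, and let $g\in\mathcal M$ be an Einstein metric with data $(\mathbf c,X,Y)$. Then $(X,Y)$ is the only point of $\mathcal C(g)$ at which $\Psi(\mathbf c,\cdot,\cdot)$ attains its global maximum. The matrices $X$ and $Y$ are diagonal.
\end{theorem}

\begin{theorem}\label{thm_sym}
Let Hypothesis~\ref{hyp} hold, and let $g\in\mathcal M$ be an Einstein metric. There exist standard bases $(e_i)$ of $\mathfrak u$ and $(f_i)$ of $\mathfrak v$ such that
\begin{align}\label{eq_round}
g(e_i,e_l)=x_1\delta_{il},\qquad g(f_i,f_l)=x_2\delta_{il},\qquad g(e_i,f_l)=-x_{12}\delta_{il}
\end{align}
for some $x_1,x_2>0$ and $x_{12}\ge0$. Consequently, $g$ is invariant under the right action of the connected subgroup whose Lie algebra is spanned by the vectors $e_i+f_i$.
\end{theorem}

Before proving these results, we write out the critical point equations for diagonal data. Suppose $X=\diag(\alpha_1,\alpha_2,\alpha_3)$ and $Y=\diag(\beta_1,\beta_2,\beta_3)$. Set
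\begin{gather*}
\rho=c_1c_2c_3,\qquad
\Gamma=\begin{pmatrix}1&-\rho\\-\rho&1\end{pmatrix},\qquad
\omega=\begin{pmatrix}\omega_1\\ \omega_2\end{pmatrix},\qquad
z_i=\begin{pmatrix}\alpha_i\\ \beta_i\end{pmatrix},\\
a_i=\eta_iz_i,\qquad w_i=\eta_i(\Gamma z_i+\omega),\qquad K_i=\eta_i(z_i\cdot\Gamma z_i+2\omega\cdot z_i)-1.
\end{gather*}
The sum in~\eqref{eq_S0} becomes $\sum_i\eta_i\,z_i\cdot\Gamma z_i$. Since $d\eta_i/dc_i=2c_i\eta_i^2$, the derivatives of $\Psi$ in $\alpha_i$, $\beta_i$ and $c_i$ vanish exactly when
\begin{align}
w_i&=z_j+z_k-\begin{pmatrix}L_1/\alpha_i\\L_2/\beta_i\end{pmatrix},\label{eq_z}\\
c_i\eta_iK_i&=c_jc_k\sum_l\eta_l\alpha_l\beta_l.\label{eq_c}
\end{align}
Multiplying~\eqref{eq_z} by $z_i$ and using $L_1+L_2=2-\omega\cdot(a_1+a_2+a_3)$, we obtain
\begin{align}\label{eq_K}
K_i=z_i\cdot(z_j+z_k)-3+\omega\cdot(2a_i+a_j+a_k).
\end{align}

A metric of the form~\eqref{eq_round} has data $c_i=c\in[0,1)$, $X=\alpha I$ and $Y=\beta I$, where
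\begin{align}\label{eq_x}
x_1=\frac\eta{\alpha^2},\qquad x_2=\frac\eta{\beta^2},\qquad x_{12}=\frac{c\eta}{\alpha\beta},\qquad\eta=\frac1{1-c^2}.
\end{align}
Put $\nu_1=\kappa_1x_1=\omega_1\eta\alpha$ and $\nu_2=\kappa_2x_2=\omega_2\eta\beta$. Equations~\eqref{eq_z} and~\eqref{eq_c} turn into
\begin{equation}\label{eq_red}
\begin{gathered}
(2-\eta)\alpha^2+\eta c^3\alpha\beta+2\nu_1=1,\qquad (2-\eta)\beta^2+\eta c^3\alpha\beta+2\nu_2=1,\\
c\,(2\alpha^2+2\beta^2-3+4\nu_1+4\nu_2-3c\alpha\beta)=0.
\end{gathered}
\end{equation}

\begin{remark}\label{rem_converse}
Under Hypothesis~\ref{hyp}, a metric of the form~\eqref{eq_round} satisfies $\Ric g=\frac12g$ if and only if~\eqref{eq_red} holds and $\Ric g=\frac12g$ on~$\mathfrak l$. Indeed, $\Ric g$ has the same symmetries as $g$, so its restriction to $\mathfrak n$ is determined by the derivatives of $S$ in $\alpha$, $\beta$ and~$c$.
\end{remark}

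\subsection{Proof of Theorem~\ref{thm_max}}

The trace constraints remove the terms $(\tr X)^2$ and $(\tr Y)^2$ from~\eqref{eq_S0}. This has the following consequence.

\begin{lemma}\label{lem_concave}
The functional $\Psi(\mathbf c,\cdot,\cdot)$ is strictly concave on $\mathcal C(g)$.
\end{lemma}

\begin{proof}
Up to an affine function, $\Psi(\mathbf c,X',Y')$ is given on $\mathcal C(g)$ by
\begin{align*}
&\Big(-\frac12\tr (X')^2-L_1\log\det X'\Big)+\Big(-\frac12\tr (Y')^2-L_2\log\det Y'\Big)\\
&\qquad-\frac12\sum_{i,l}\eta_l\big((X'_{li})^2+(Y'_{li})^2-2c_l\hat c_iX'_{li}Y'_{li}\big).
\end{align*}
The last line is a negative-definite quadratic form because $|c_l\hat c_i|<1$. The second derivative of the first bracket in the direction of a symmetric matrix $E$ is
\begin{align*}
-\tr E^2+L_1\tr\big((X')^{-1}E(X')^{-1}E\big).
\end{align*}
The second trace lies between $0$ and $\alpha_0^{-2}\tr E^2$, and $L_1\le\alpha_0^2$ by Proposition~\ref{prop_bound}. Thus, the first bracket is concave. The same applies to the second.
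\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_max}]
The pair $(X,Y)$ lies in $\mathcal C(g)$, and the differential of $\Psi$ vanishes there by Proposition~\ref{prop_var}. By Lemma~\ref{lem_concave}, $\Psi$ decreases strictly along every segment in $\mathcal C(g)$ that starts at $(X,Y)$. This proves the first assertion.

Let $\epsilon$ be a diagonal matrix with diagonal entries $\pm1$. The map $(X',Y')\mapsto(\epsilon X'\epsilon,\epsilon Y'\epsilon)$ preserves $\mathcal C(g)$. According to~\eqref{eq_S0} and~\eqref{eq_Psi}, it also preserves $\Psi(\mathbf c,\cdot,\cdot)$. It must therefore fix $(X,Y)$. As $\epsilon$ is arbitrary, $X$ and $Y$ are diagonal.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_sym}}

In this subsection, $g$ is an Einstein metric and Hypothesis~\ref{hyp} holds. By Theorem~\ref{thm_max}, the data of $g$ are diagonal, so they satisfy~\eqref{eq_z}--\eqref{eq_K}. Inequalities between vectors in $\mathbb R^2$ are understood componentwise.

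\begin{lemma}\label{lem_signs}
We have $K_i\ge1$ for all $i$. Either $c_1=c_2=c_3=0$ or $\rho>0$.
\end{lemma}

\begin{proof}
Formulas~\eqref{eq_K} and~\eqref{eq_bound} give
\begin{align*}
K_i\ge2(\alpha_0^2+2\omega_1\alpha_0)+2(\beta_0^2+2\omega_2\beta_0)-3\ge1.
\end{align*}
If one of the $c_i$ vanishes, then~\eqref{eq_c} shows that the other two vanish as well. If none does, we multiply~\eqref{eq_c} by $c_i$ and obtain $\rho>0$.
\end{proof}

Negating two of the vectors $v_i$ changes the signs of two of the $c_i$ and leaves $Y$ unchanged. We may therefore assume $c_i\ge0$ for all~$i$.

Our next step is to compare~\eqref{eq_z} for two indices $i\ne j$. Define
\begin{align*}
\Delta_{ij}=\diag\Big(1-\frac{L_1}{\alpha_i\alpha_j},\,1-\frac{L_2}{\beta_i\beta_j}\Big),\qquad R_{ij}=\eta_i\Gamma+\Delta_{ij},\qquad r_{ij}=\Delta_{ij}z_j-\eta_i\omega.
\end{align*}
By Proposition~\ref{prop_bound}, the entries of $\Delta_{ij}$ are non-negative. Thus, $R_{ij}$ is a positive-definite $2\times2$ matrix with non-positive off-diagonal entries. Its inverse has non-negative entries.

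\begin{lemma}\label{lem_mono}
The following identities hold:
\begin{gather}
w_i=\Delta_{ij}z_j+z_k,\qquad w_j=\Delta_{ij}z_i+z_k,\label{eq_w}\\
a_i-a_j=(\eta_i-\eta_j)R_{ij}^{-1}r_{ij},\qquad r_{ij}\cdot z_i=z_i\cdot z_j-2+\omega\cdot(a_j+a_k).\label{eq_a}
\end{gather}
Moreover, $r_{ij}\ge0$. If $\eta_i\ge\eta_j$, then $z_i\le z_j$ and $a_i\ge a_j$.
\end{lemma}

\begin{proof}
Formulas~\eqref{eq_w} restate~\eqref{eq_z}. They show that $w_j>0$ and $w_i+\Delta_{ij}z_i=w_j+\Delta_{ij}z_j$. The last equality can be written as
\begin{align}\label{eq_diff}
R_{ij}(z_j-z_i)=(\eta_i-\eta_j)(\Gamma z_j+\omega)=\frac{\eta_i-\eta_j}{\eta_j}\,w_j.
\end{align}
Hence $z_i\le z_j$ when $\eta_i\ge\eta_j$. Applying $R_{ij}$ to $a_i-a_j=(\eta_i-\eta_j)z_j-\eta_i(z_j-z_i)$ and using~\eqref{eq_diff}, we obtain the first identity in~\eqref{eq_a}.

By the definition of $L_1$, the first component of $r_{ij}$ equals
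\begin{align*}
\frac{\alpha_i\alpha_j-1+\omega_1(\eta_j\alpha_j+\eta_k\alpha_k)}{\alpha_i}.
\end{align*}
This is non-negative by~\eqref{eq_bound}. The second component is analogous. These expressions yield the second identity in~\eqref{eq_a}, and the first one now gives $a_i\ge a_j$ when $\eta_i\ge\eta_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_sym}]
It suffices to show that $\eta_1=\eta_2=\eta_3$. Indeed, in that case the $c_i$ coincide, and so do the $z_i$ by Lemma~\ref{lem_mono}. This gives~\eqref{eq_round}. The operators $\ad(e_i+f_i)$ are then skew-symmetric on $\mathfrak n$, and they are skew-symmetric on $\mathfrak l$ by Remark~\ref{rem_adapted}.

Assume the $\eta_i$ are not all equal. Our equations are symmetric in the indices, so we may suppose $\eta_1\ge\eta_2\ge\eta_3$ and $\eta_1>\eta_3$. Lemmas~\ref{lem_signs} and~\ref{lem_mono} imply
\begin{align}\label{eq_order}
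c_1\ge c_2\ge c_3>0,\qquad z_1\le z_2\le z_3,\qquad a_1\ge a_2\ge a_3.
\end{align}
Denote
\begin{align*}
t_i=\frac1{\eta_i-1}=\frac1{c_i^2}-1,\qquad m=\rho\sum_l\eta_l\alpha_l\beta_l,\qquad \Omega=\omega\cdot a_3.
\end{align*}
Equation~\eqref{eq_c} is equivalent to each of the equalities
\begin{align}\label{eq_Km}
K_i=mt_i,\qquad \eta_iK_i=\frac m{c_i^2}=m(1+t_i).
\end{align}
We will derive incompatible upper and lower bounds for $K_1$.

\emph{The upper bound.} By~\eqref{eq_Km} and the definition of $K_i$,
\begin{align*}
\eta_i+m+mt_i=\eta_i(K_i+1)=a_i\cdot\Gamma a_i+2\eta_i\,\omega\cdot a_i.
\end{align*}
Subtract this formula for $i=3$ from the one for $i=1$. Since $t_1-t_3=-(\eta_1-\eta_3)t_1t_3$, the result is
\begin{align*}
(\eta_1-\eta_3)(1-K_1t_3)=(a_1-a_3)\cdot(w_1+w_3)+(\eta_1-\eta_3)\,\omega\cdot(a_1+a_3).
\end{align*}
In view of~\eqref{eq_a}, this means
\begin{align*}
1-K_1t_3=r_{13}\cdot R_{13}^{-1}(w_1+w_3)+\omega\cdot(a_1+a_3).
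\end{align*}
The definition of $w_1$ and formula~\eqref{eq_w} for $w_3$ give $w_1+w_3=R_{13}z_1+\eta_1\omega+z_2$. Consequently, $R_{13}^{-1}(w_1+w_3)\ge z_1$. As $r_{13}\ge0$, the second identity in~\eqref{eq_a} yields
\begin{align*}
1-K_1t_3\ge z_1\cdot z_3-2+\omega\cdot(a_1+a_2+2a_3).
\end{align*}
At the same time, \eqref{eq_K} and~\eqref{eq_order} show that $K_1\le2z_1\cdot z_3-3+\omega\cdot(2a_1+a_2+a_3)$. Eliminating $z_1\cdot z_3$, we find
\begin{align}\label{eq_upper}
K_1(1+2t_3)\le3-\omega\cdot(a_2+3a_3)\le3-4\Omega.
\end{align}

\emph{The lower bound.} Because $K_1\ge1$, inequality~\eqref{eq_upper} implies $\Omega<\frac12$ and $t_3\le1$. The latter means $\eta_3\ge2$. Write $\Omega=\Omega_1+\Omega_2$ with $\Omega_1=\omega_1\eta_3\alpha_3$ and $\Omega_2=\omega_2\eta_3\beta_3$. Put
\begin{align*}
\alpha_*=\sqrt{1-\Omega_1},\qquad\beta_*=\sqrt{1-\Omega_2}.
\end{align*}
By~\eqref{eq_bound}, $\alpha_0^2\ge1-2\omega_1\alpha_3\ge\alpha_*^2$. Hence $\alpha_l\ge\alpha_*$ for all $l$, and similarly $\beta_l\ge\beta_*$. We claim that
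\begin{align}\label{eq_claim}
K_l\le\frac{\alpha_l\beta_l}{\alpha_*\beta_*}K_1,\qquad l=1,2,3.
\end{align}
This is clear for $l=1$. Let $\{l,k\}=\{2,3\}$. Formulas~\eqref{eq_K} and~\eqref{eq_order} give
\begin{align*}
K_1\ge\alpha_*\alpha_k+\alpha_*^2+2\beta_*^2-3+4\Omega\ge\alpha_*\alpha_k,
\end{align*}
and likewise $K_1\ge\beta_*\beta_k$. Using the same formulas again, we obtain
\begin{align*}
K_l-K_1&=(z_l-z_1)\cdot z_k+\omega\cdot(a_l-a_1)\le(\alpha_l-\alpha_*)\alpha_k+(\beta_l-\beta_*)\beta_k\\
&\le K_1\Big(\frac{\alpha_l}{\alpha_*}+\frac{\beta_l}{\beta_*}-2\Big)\le K_1\Big(\frac{\alpha_l\beta_l}{\alpha_*\beta_*}-1\Big).
\end{align*}
This proves~\eqref{eq_claim}. Together with~\eqref{eq_Km}, it implies
\begin{align*}
m=\rho\sum_l\eta_l\alpha_l\beta_l\ge\frac{\rho\alpha_*\beta_*}{K_1}\sum_l\eta_lK_l=\frac{m\rho\alpha_*\beta_*}{K_1}\sum_l\frac1{c_l^2}.
\end{align*}
Now $\alpha_*\beta_*\ge1-\Omega$, and the inequality of arithmetic and geometric means gives $\rho\sum_lc_l^{-2}\ge3\rho^{1/3}\ge3c_3$. Therefore,
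\begin{align*}
K_1(1+2t_3)\ge3(1-\Omega)\frac{1+2t_3}{\sqrt{1+t_3}}>3-3\Omega.
\end{align*}
This contradicts~\eqref{eq_upper}.
\end{proof}

\section{The product of two three-spheres}\label{sec_S3}

In this section, $G=SU(2)\times SU(2)$ and $H$ is trivial. Thus, $\mathcal M$ consists of all the left-invariant metrics on $S^3\times S^3$.

\begin{theorem}\label{thm_S3}
Up to scaling and inner automorphisms, the left-invariant Einstein metrics on $SU(2)\times SU(2)$ are those given by~\eqref{eq_round} with $(x_1,x_2,x_{12})$ equal to
\begin{align*}
(1,1,0),\qquad(2,1,1),\qquad(1,2,1),\qquad(2,2,1).
\end{align*}
The first three are isometric to a product of two round metrics of the same radius. The fourth is the nearly K\"ahler metric.
\end{theorem}

\begin{proof}
Since $\mathfrak l=\{0\}$, Hypothesis~\ref{hyp} holds and $\nu_1=\nu_2=0$. By Theorem~\ref{thm_sym} and Remark~\ref{rem_converse}, it remains to solve~\eqref{eq_red}. If $c=0$, then $\alpha=\beta=1$, and we obtain the first triple. Suppose $c>0$. The difference of the first two equations is $(2-\eta)(\alpha^2-\beta^2)=0$.

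If $\eta=2$, then $c=1/\sqrt2$, and~\eqref{eq_red} reduces to $\alpha\beta=\sqrt2$ and $\alpha^2+\beta^2=3$. Hence $\{\alpha^2,\beta^2\}=\{1,2\}$. Formulas~\eqref{eq_x} give the second and third triples.

If $\alpha=\beta$, then~\eqref{eq_red} reduces to
\begin{align*}
\alpha^2(1+c-c^2)=1+c,\qquad\alpha^2(4-3c)=3.
\end{align*}
Thus, $(1+c)(4-3c)=3(1+c-c^2)$, which means $c=\frac12$ and $\alpha^2=\frac65$. We obtain $\frac59(2,2,1)$.

The second metric is the pullback of the first under the diffeomorphism $(a,b)\mapsto(a,ba^{-1})$, and the third is obtained from the second by swapping the factors. The fourth is the normal homogeneous metric on $SU(2)^3/\diag SU(2)$, which is the nearly K\"ahler metric.
\end{proof}

Nikonorov and Rodionov~\cite{NR03} proved that a compact simply connected homogeneous Einstein 6-manifold is homothetic to a symmetric space, to a manifold from items~1 and~2 below, or to $SU(2)\times SU(2)$ with a left-invariant metric. Theorem~\ref{thm_S3} completes their list.

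\begin{corollary}
A compact simply connected homogeneous Einstein manifold of dimension~6 is either a symmetric space or homothetic to one of the following:
\begin{enumerate}
\item the space $\mathbb CP^3=Sp(2)/(Sp(1)\times U(1))$ with its non-symmetric invariant Einstein metric;
\item the flag manifold $SU(3)/T^2$ with its normal metric or its K\"ahler--Einstein metric;
\item the product $S^3\times S^3$ with its nearly K\"ahler metric.
\end{enumerate}
\end{corollary}

\section{Products of quaternionic spheres}\label{sec_spheres}

Let $G=Sp(p+1)\times Sp(q+1)$ and $H=Sp(p)\times Sp(q)$ with $p,q\ge1$. Then $M=S^{4p+3}\times S^{4q+3}$, $\mathfrak n=\mathfrak{sp}(1)\oplus\mathfrak{sp}(1)$ and $\mathfrak l=\mathbb H^p\oplus\mathbb H^q$. Hypothesis~\ref{hyp} is satisfied.

\begin{theorem}\label{thm_spheres}
Up to scaling and the right action of $Sp(1)\times Sp(1)$, there are exactly eight $G$-invariant Einstein metrics on $S^{4p+3}\times S^{4q+3}$. Four of them are products of Einstein metrics on the two spheres. In the other four, the spheres are not orthogonal.
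\end{theorem}

The proof leads to the polynomials
\begin{align*}
P_0(s)=\big(p+\tfrac32\big)s^2-Cs+p,\qquad P_1(s)=ps^2-Cs+3p,\qquad C=(p+2)\sqrt{2p}.
\end{align*}
We need the following fact about them.

\begin{lemma}\label{lem_quartic}
For every $t\ge0$, the equation
\begin{align}\label{eq_quartic}
(2+t^2)P_0(s)+(1+s^2)P_1(s)=0
\end{align}
has exactly two solutions $s>0$. They are given by $\log(1+s^2)=F_p^\pm(\log(1+t^2))$, where $F_p^-$ and $F_p^+$ are positive bounded smooth functions on $[0,\infty)$ with disjoint ranges and $|(F_p^\pm)'|<1$.
\end{lemma}

\begin{proof}
The roots of $P_0$ are $s_0^-=\sqrt{2p}/(2p+3)$ and $s_0^+=\sqrt{2p}$. The difference $N=P_0-P_1=\frac32s^2-2p$ changes sign at the point $\sqrt{4p/3}$, which lies between them. Consequently, $P_1$ has roots $s_1^\pm$ such that
\begin{align*}
s_0^-<s_1^-<\sqrt{4p/3}<s_0^+<s_1^+.
\end{align*}
The function $W=-P_1/P_0$ is positive exactly on the intervals $J^\pm=(s_0^\pm,s_1^\pm)$. It tends to $\infty$ at their left endpoints and to $0$ at their right endpoints. With $\xi=\log(1+s^2)$ and $\xi'=\log(1+t^2)$, equation~\eqref{eq_quartic} becomes
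\begin{align*}
\log(1+e^{\xi'})=\xi+\log W(s),\qquad s\in J^-\cup J^+.
\end{align*}
The derivative of the left-hand side in $\xi'$ lies in $(0,1)$. We will show that $|d\log W/d\xi|>2$ on $J^\pm$. It will follow that the right-hand side maps each interval onto $\mathbb R$ with derivative in $\xi$ less than $-1$, which implies the lemma.

Fix $s\in J^\pm$ and put $\theta=W(s)/(1+W(s))\in(0,1)$. Then $P_0(s)=(1-\theta)N(s)$ and $P_1(s)=-\theta N(s)$. Thus, $s$ is a root of the quadratic $\theta P_0+(1-\theta)P_1$, whose discriminant is
\begin{align*}
D=D_0+2p\theta(4p-9+6\theta),\qquad D_0=2p(p^2-2p+4).
\end{align*}
The derivative of this quadratic at $s$ is $\pm\sqrt D$. Hence $|W'/W|=\sqrt D/(\theta(1-\theta)|N|)$ at $s$, and the required inequality is
\begin{align}\label{eq_goal}
(1+s^2)\sqrt D>4s\theta(1-\theta)|N(s)|.
\end{align}
Since $\theta(4p-9+6\theta)\ge-\frac{25}{24}$, we have $D>p^2$. Since $p^2-2p+4\ge3$, we also have $D-(1-\theta)^2D_0\ge2p\theta(1+3\theta)>0$.

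On $J^-$, we have $|N|<2p$. The right-hand side of~\eqref{eq_goal} is then less than $2ps$, and the left-hand side is greater than $2ps$.

On $J^+$, we have $\theta|N|=-P_1$, so it suffices to check that
\begin{align}\label{eq_goal2}
(1+s^2)\sqrt{D_0}+4sP_1(s)>0.
\end{align}
If $p\ge2$, then $P_1$ increases on $J^+$, and $P_1(s)>P_1(\sqrt{2p})=-p$. As $\sqrt{D_0}\ge2p$, inequality~\eqref{eq_goal2} follows. If $p=1$, the left-hand side of~\eqref{eq_goal2} is
\begin{align*}
4s^3-(12\sqrt2-\sqrt6)s^2+12s+\sqrt6&>4s^3-14.54s^2+11.932s+2.3826\\
&=(s-1.9)^2(4s+0.66)\ge0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_spheres}]
By Theorem~\ref{thm_sym}, we only need to consider metrics of the form~\eqref{eq_round} in fixed standard bases. The numbers $x_1$, $x_2$ and $c$ and the scalar product $g_{\mathfrak l}$ are invariants of the right action of $Sp(1)\times Sp(1)$. Thus, distinct solutions with $\lambda=\frac12$ are inequivalent. If $c=0$, the metric is a product. Each factor has exactly two invariant Einstein metrics with $\lambda=\frac12$ by~\cite{Z82}, which gives four solutions. Suppose from now on that $c>0$.

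We begin with the Einstein equation on $\mathfrak l$. Let $g|_{\mathbb H^p}$ be $y$ times the metric on $\mathbb HP^p$ with sectional curvature in $[1,4]$. The coefficients in Lemma~\ref{lem_split} can be read off from the canonical variation of the Hopf fibration~\cite[Chapter~9]{B87}. The part of $S$ that depends on $y$ is
\begin{align*}
\frac{16p(p+2)}y-\kappa_1\tau_1,\qquad\kappa_1=\frac{16p}{y^2}.
\end{align*}
The Einstein equation on $\mathbb H^p$ is therefore $(4p+8)/y-24x_1/y^2=\frac12$, or
\begin{align}\label{eq_hor}
C\sqrt{2\kappa_1}=p+3\nu_1.
\end{align}
The equation on $\mathbb H^q$ is analogous.

Next, we solve~\eqref{eq_red}. Put $\phi_1=c\beta/\alpha$, $\phi_2=c\alpha/\beta$ and $\mu=\eta c\alpha\beta$. The system becomes
\begin{gather*}
\mu\Big(\frac1{\phi_1}-2\phi_2+\phi_1\phi_2\Big)=1-2\nu_1,\qquad \mu\Big(\frac1{\phi_2}-2\phi_1+\phi_1\phi_2\Big)=1-2\nu_2,\\
\mu(1-\phi_1\phi_2)\Big(\frac2{\phi_1}+\frac2{\phi_2}-3\Big)=3-4\nu_1-4\nu_2.
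\end{gather*}
It is linear in $\mu$, $\nu_1$ and $\nu_2$, and it is equivalent to
\begin{align}\label{eq_nu}
\mu(3-2\phi_1-2\phi_2+\phi_1\phi_2)=1,\qquad 2\nu_a=\frac{\mu(1-\phi_a)(2\phi_a-1)}{\phi_a},\qquad a=1,2.
\end{align}
Since $\mu$ and $\nu_a$ are positive, $\phi_a$ lies in $(\frac12,1)$. Conversely, any $\phi_1,\phi_2\in(\frac12,1)$ determine positive numbers $\mu,\nu_1,\nu_2$ through~\eqref{eq_nu}. These determine $c$, $\alpha$, $\beta$ and $\kappa_a=\nu_a/x_a$, and hence a unique metric satisfying~\eqref{eq_red}.

Write $\phi_a=(1+s_a^2)/(2+s_a^2)$ with $s_a>0$, and set $\Sigma=3+s_1^2+s_2^2$. Using~\eqref{eq_nu} and $x_1=\eta^2\phi_1/\mu$, we compute
\begin{align*}
\nu_1=\frac{s_1^2(2+s_2^2)}{2(1+s_1^2)(\Sigma+2)},\qquad
x_1=\frac{(1+s_1^2)(2+s_2^2)(\Sigma+2)}{\Sigma^2},\qquad
\sqrt{2\kappa_1}=\frac{s_1\Sigma}{(1+s_1^2)(\Sigma+2)}.
\end{align*}
Equation~\eqref{eq_hor} becomes
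\begin{align*}
Cs_1\Sigma=p(1+s_1^2)(\Sigma+2)+\tfrac32s_1^2(2+s_2^2).
\end{align*}
Because $\Sigma=(2+s_2^2)+(1+s_1^2)$, this is~\eqref{eq_quartic} with $(s,t)=(s_1,s_2)$. The equation on $\mathbb H^q$ is obtained by swapping $s_1$ with $s_2$ and replacing $p$ by~$q$.

By Remark~\ref{rem_converse} and Lemma~\ref{lem_quartic}, the Einstein metrics with $c>0$ correspond to the solutions of
\begin{align*}
\xi_1=F_p^{\epsilon_1}(\xi_2),\qquad\xi_2=F_q^{\epsilon_2}(\xi_1),\qquad\epsilon_1,\epsilon_2\in\{+,-\},
\end{align*}
where $\xi_a=\log(1+s_a^2)$. For each choice of signs, the function $F_p^{\epsilon_1}(F_q^{\epsilon_2}(\xi))-\xi$ is strictly decreasing, positive at $0$ and negative for large~$\xi$. It has exactly one zero. Thus, there are exactly four solutions with $c>0$.
\end{proof}

\begin{example}
Take $\epsilon_1=\epsilon_2=-$. The product of the roots of $P_1$ is~3, so $J^-\subset(0,3/\sqrt{2p})$. As $p$ and $q$ tend to infinity, $s_1$ and $s_2$ tend to~$0$. Hence $c\to\frac12$ and $x_1,x_2\to\frac{10}9$. The metrics on the fibres of $S^{4p+3}\times S^{4q+3}\to\mathbb HP^p\times\mathbb HP^q$ converge to the nearly K\"ahler metric of Theorem~\ref{thm_S3}.
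\end{example}

\begin{thebibliography}{99}

\bibitem{ADF96} D.~Alekseevsky, I.~Dotti and C.~Ferraris, Homogeneous Ricci positive 5-manifolds, Pacific J. Math. 175 (1996), 1--12.

\bibitem{BCHL18} F.~Belgun, V.~Cort\'es, A.~S.~Haupt and D.~Lindemann, Left-invariant Einstein metrics on $S^3\times S^3$, J. Geom. Phys. 128 (2018), 128--139.

\bibitem{B87} A.~L.~Besse, Einstein manifolds, Springer-Verlag, Berlin, 1987.

\bibitem{J69} G.~R.~Jensen, Homogeneous Einstein spaces of dimension four, J. Differential Geom. 3 (1969), 309--349.

\bibitem{J73} G.~R.~Jensen, Einstein metrics on principal fibre bundles, J. Differential Geom. 8 (1973), 599--614.

\bibitem{M76} J.~Milnor, Curvatures of left invariant metrics on Lie groups, Adv. Math. 21 (1976), 293--329.

\bibitem{N04} Yu.~G.~Nikonorov, Compact homogeneous Einstein 7-manifolds, Geom. Dedicata 109 (2004), 7--30.

\bibitem{NR03} Yu.~G.~Nikonorov and E.~D.~Rodionov, Compact homogeneous Einstein 6-manifolds, Differential Geom. Appl. 19 (2003), 369--378.

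\bibitem{P20} A.~Pulemotov, Maxima of curvature functionals and the prescribed Ricci curvature problem on homogeneous spaces, J. Geom. Anal. 30 (2020), 987--1010; arXiv:1808.10798.

\bibitem{W92} M.~Y.~Wang, Einstein metrics and quaternionic K\"ahler manifolds, Math. Z. 210 (1992), 305--325.

\bibitem{WZ86} M.~Y.~Wang and W.~Ziller, Existence and non-existence of homogeneous Einstein metrics, Invent. Math. 84 (1986), 177--194.

\bibitem{Z82} W.~Ziller, Homogeneous Einstein metrics on spheres and projective spaces, Math. Ann. 259 (1982), 351--358.

\end{thebibliography}

\end{document}
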